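\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inv}{Inv}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\title{Hofer's distance, the action and the $C^0$ norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in a Liouville domain of any dimension, Hofer's distance between two
Hamiltonian isotopic exact Lagrangians is at most the largest difference of action
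between their intersection points. The method also shows that this distance is
$C^0$-continuous, and extends Hofer's $C^0$-energy inequality from $\R^{2n}$ to all
Stein manifolds.
\end{abstract}

\section{Introduction and results}

Our starting point is a note by Humili\`ere \cite{humiliere}. He bounded Hofer's
distance between two diameters of the disk by the Maslov index gap of their
intersection points, and raised the same problem in higher dimension. We begin with
the settings in which we shall study it.

Let $(M,\omega)$ be a connected symplectic manifold without boundary, of positive
dimension. Our sign convention is $\omega(X_H,\cdot)=dH$. Unless otherwise stated,
Hamiltonians have compact support, and $\Ham(M)$ is the group of their time-one maps
$\phi_H^1$. We write $\osc=\sup-\inf$, the oscillation over the empty set being $0$.
\emph{Hofer's norm}, and \emph{Hofer's distance} between two Hamiltonian isotopic closed
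subsets, are
$$\|\phi\|=\inf_{\phi_H^1=\phi}\int_0^1\osc_M H_t\,dt,\qquad
d(K,L)=\inf_{\phi(K)=L}\|\phi\|.$$
Their non-degeneracy (see \cite{chekanov} for Lagrangians) will not be used.

Suppose that $\omega=d\lambda$, and define the Liouville field $Z$ by
$\omega(Z,\cdot)=\lambda$. Let $\rho_s$ be its flow at time $\log s$, so that
$\rho_s^*\lambda=s\lambda$. We call $(M,\lambda)$ \emph{contracting} if $\rho_s$ is
defined on all of $M$ for every $s\in(0,1]$. This is the case for the interior of a
Liouville domain and for its completion, hence for open balls, $\R^{2n}$ and cotangent
bundles.

Let $K\subset M$ be a connected and properly embedded Lagrangian. We call it
\emph{admissible} if it is compact and $\lambda|_K$ is exact, or if it is non-compact
and $\lambda|_K=0$. The standard diameter $\R^n\cap B^{2n}$ of the ball is of the second
kind. If $L$ is Hamiltonian isotopic to $K$, then $\lambda|_K$ and $\lambda|_L$ have
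compactly supported primitives $f_K$ and $f_L$. The \emph{action} of an intersection
point is
$$\A(x)=f_L(x)-f_K(x),\qquad x\in K\cap L.$$
The \emph{action gap} $\osc_{K\cap L}\A$ depends only on the two Lagrangians.

\medskip
Much is known about lower bounds for $d$. It is unbounded on the diameters of the disk
\cite{khanevsky} and of the ball \cite{seyfaddini-ball}, and on the equators of the
sphere \cite{ps}. Floer theory bounds it from below by certain differences of actions
\cite{leclercq,ks}. On the other hand, to our knowledge, general upper bounds in terms of
the intersection points exist only for curves on surfaces. Khanevsky \cite{khanevsky}
uses the number of these points, Humili\`ere their indices, and Dietzsch \cite{dietzsch}
an exponentially weighted sum of the lengths of the Floer bars. All three remove bigons
one after the other, which cannot be done in higher dimension. Our first result holds in
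every dimension and needs no transversality.

\begin{theo}\label{theo action}
Let $K$ be an admissible Lagrangian in a contracting manifold. For any $L$ which is
Hamiltonian isotopic to $K$,
$$d(K,L)\leq\osc_{K\cap L}\A .$$
\end{theo}

\begin{remark}
The inequality is sharp, and it computes the distance in new cases. Let $K$ and $L$ be
compact and transverse, in a Liouville domain. Their Floer homology is $H_*(K;\Z_2)$, and
any two of its spectral invariants differ by at most $d(K,L)$ \cite{leclercq,ks}. If
$\sharp(K\cap L)=\dim H_*(K;\Z_2)$, the Floer differential vanishes, so that every action
value is a spectral invariant. We then get
$$d(K,L)=\max\A-\min\A.$$
For graphs in a cotangent bundle, this formula is due to Milinkovi\'c \cite{milinkovic}.
\end{remark}

In the disk, the action is controlled by the index. Thus Theorem \ref{theo action}
contains an estimate of Humili\`ere's type, with slope $\frac12$ instead of $1$ and a
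larger additive constant. Transversality and the index $\mu$ are understood as in
\cite{humiliere}, and are recalled in the proof.

\begin{corol}\label{corol disk}
In the disk of area $1$, any diameter $L$ transverse to the standard one $L_0$ satisfies
$d(L_0,L)\leq\frac12(\mu_{\max}-\mu_{\min})+2$.
\end{corol}

\begin{remark}
We thus answer the higher-dimensional problem with the action in place of the index. We
do not know whether the index gap alone bounds $d$ in the ball of dimension at least $4$.
\end{remark}

For a diffeomorphism, invariant measures play the role of intersection points. Given
$\phi\in\Ham(M)$, let $\Inv(\phi)$ be the set of its invariant Borel probability
measures, and let $\sigma_\phi$ be the compactly supported function such that
$\phi^*\lambda-\lambda=d\sigma_\phi$.

\begin{theo}\label{theo mean action}
If $M$ is contracting, then any $\phi\in\Ham(M)$ satisfies
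$$\|\phi\|\leq\osc_{\nu\in\Inv(\phi)}\int\sigma_\phi\,d\nu.$$
\end{theo}

We now turn to the $C^0$ topology. Fix a Riemannian metric and set
$|\phi|=\max_x\dist(x,\phi(x))$. Hofer \cite{hofer} proved that on $\R^{2n}$
$$\|\phi\|\leq C\cdot\mathrm{diam}(\mathrm{supp}\,\phi)\cdot|\phi|.$$
His proof relies on the translations of $\R^{2n}$. On other manifolds, $C^0$ estimates
have been obtained for a smaller quantity, the spectral norm (see for instance
\cite{seyfaddini-paths,bhs}). We obtain them for Hofer's norm itself.

By a \emph{Stein manifold} we mean a connected, properly embedded complex submanifold of
some $\C^N$, with the restriction of the standard symplectic form. The completion of any
Weinstein domain, for example the cotangent bundle of any closed manifold, is
symplectomorphic to a Stein manifold \cite[Chapters 11 and 13]{ce}.

\begin{theo}\label{theo stein}
Let $W$ be a compact subset of a Stein manifold $M$. There exist $C,\eps_0>0$ such that
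any $\phi\in\Ham(M)$ supported in $W$ with $|\phi|\leq\eps_0$ satisfies
$$\|\phi\|\leq C\,|\phi|.$$
In Euclidean $\R^{2n}$, one has $\|\phi\|\leq 2w\,|\phi|$ for every $\phi$ whose support
lies between two parallel hyperplanes at distance $w$.
\end{theo}

This fails in finite volume. Indeed, Hofer's norm then dominates the Calabi invariant,
which is not $C^0$-continuous (see \cite{epp}). For Lagrangians, Theorem
\ref{theo action} shows that this obstruction disappears.

\begin{theo}\label{theo lagrangian C0}
Let $M$ be the interior of a Liouville domain, with a metric defined on its completion,
and let $K\subset M$ be a compact connected exact Lagrangian. There exist $C,\eps_0>0$
such that any $\phi\in\Ham(M)$ with $|\phi|\leq\eps_0$ satisfies
$$d(K,\phi(K))\leq C\,|\phi|.$$
\end{theo}

\begin{remark}
Dietzsch \cite{dietzsch} proved continuity for curves in the annulus, along sequences
with a bounded number of intersection points.
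\end{remark}

\begin{remark}
By Theorem \ref{theo stein}, a uniformly convergent sequence of Hamiltonian
diffeomorphisms supported in $W$ is a Cauchy sequence for Hofer's norm. Therefore this
norm, and every Hofer-Lipschitz function, extends continuously to the limiting
homeomorphisms. We do not know whether Theorem \ref{theo stein} holds on complete
Liouville manifolds which are not Weinstein.
\end{remark}

Here is an outline of the proofs, which use no Floer theory. The function $d(K,\cdot)$ is
invariant under the stabilizer of $K$, a fact which underlies Khanevsky's reduced diameter
space. We deduce that its derivative along an isotopy is controlled by the values of the
Hamiltonian \emph{at the intersection points only}. In the same way, the derivative of
Hofer's norm is controlled by integrals against invariant measures (Section 2). We then
contract everything along the Liouville flow, as Hofer did in $\R^{2n}$. This divides the
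distance by two, and the Hamiltonian of this motion equals the action at the intersection
points. For the $C^0$ estimates, the difficulty is that a $C^0$-small map may have very
large actions. We compose it with a small flow, which drives the invariant measures, or
the intersection points, to a region where the action is known (Sections 3 and 4).

\section{Two lemmas on Hofer's distance}

In this section, $M$ is any symplectic manifold. A path $(\phi_t)$ in $\Ham(M)$, indexed
by a compact interval, is \emph{generated} by $H$ if
$\partial_t\phi_t=X_{H_t}\circ\phi_t$. It need not pass through the identity. If
$(\psi_t)$ is generated by $G$, then the paths $(\phi_t\psi_t)$ and
$(\psi_t^{-1}\phi_t)$ are generated respectively by
\begin{equation}\label{composition}
H_t+G_t\circ\phi_t^{-1}\qquad\text{and}\qquad(H_t-G_t)\circ\psi_t.
\end{equation}

\begin{lemma}\label{lemma intersection}
Let $K\subset M$ be closed, let $(\phi_t)$ be generated by $H$, and set $L_t=\phi_t(K)$.
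The function $D(t)=d(K,L_t)$ is Lipschitz and, wherever it is differentiable,
$$|D'(t)|\leq\osc_{K\cap L_t}H_t.$$
\end{lemma}

\begin{proof}
The first assertion follows from the triangle inequality. Fix $t_0$ and let $[a,b]$ be
the smallest interval containing $H_{t_0}(K\cap L_{t_0})$, with $a=b=0$ if this set is
empty. We may assume that $a\leq0\leq b$. If $K$ is not compact, this is automatic, since
$K\cap L_{t_0}$ has points outside the support of $H$. If $K$ is compact, we subtract
from $H$ a compactly supported function equal to $a$ near $\bigcup_tL_t$, which does not
change the motion of $L_{t_0}$.

Let $\eps>0$ and $J=(a-\eps,b+\eps)$. Since $0\in J$, the set
$$Q=\{x\in L_{t_0}\,|\,H_{t_0}(x)\notin J\}$$
is compact. It is disjoint from $K$, so we can choose a smooth function $\chi:M\to[0,1]$
equal to $1$ near $K$ and to $0$ on $Q$. Then $\chi H_{t_0}$ maps $L_{t_0}$ into a compact
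subset of $J$. Hence $\chi H_t$ maps $L_t$ into $J$ for $t$ close to $t_0$. We only
consider such values of $t$.

Let $(\psi_t)$ be generated by $(1-\chi)H_t$, with $\psi_{t_0}=\mathrm{Id}$, and set
$L'_t=\psi_t^{-1}(L_t)$. Since $\psi_t$ is the identity near $K$, we have
$d(K,L'_t)=D(t)$. By \eqref{composition}, the sets $L'_t$ are the images of $L_{t_0}$
under the flow of $E_t=(\chi H_t)\circ\psi_t$. Moreover $E_t(L'_t)\subset J$.

Finally, let $u:\R\to[a-2\eps,b+2\eps]$ be smooth and equal to the identity on $J$. The
Hamiltonian $u\circ E_t$ has compact support and coincides with $E_t$ near $L'_t$. So its
flow also carries $L_{t_0}$ to $L'_t$, and
$$|D(t)-D(t_0)|\leq d(L_{t_0},L'_t)\leq(b-a+4\eps)\,|t-t_0|.$$
We let $t\to t_0$, and then $\eps\to0$.
\end{proof}

\begin{remark}
It follows that $d(K,L)$ is the infimum of $\int_0^1\osc_{K\cap L_t}H_t\,dt$ over all
isotopies from $K$ to $L$. Usher \cite{usher} proved this formula with $L_t$ in place of
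$K\cap L_t$, which corresponds to the last step above. The lemma is also close in spirit
to the existence of fixed extrema along Hofer geodesics \cite{bp,lm}, and to the theorem
of Allais and Arlove \cite{aa} that their Legendrian order selectors are lengths of Reeb
chords.
\end{remark}

The second lemma uses Birkhoff sums to shorten a path, an idea which appears in
Polterovich's work \cite{polterovich}.

\begin{lemma}\label{lemma measures}
Let $(\phi_t)$ be generated by $H$. The function $D(t)=\|\phi_t\|$ is Lipschitz and,
wherever it is differentiable,
$$|D'(t)|\leq\osc_{\nu\in\Inv(\phi_t)}\int H_t\,d\nu.$$
\end{lemma}

\begin{proof}
Again $D$ is Lipschitz by the triangle inequality. Fix $t_0$ and write $f=\phi_{t_0}$,
$h=H_{t_0}$. Let $u$ be a compactly supported function, and let $(\psi_t)$ be its flow,
with $\psi_{t_0}=\mathrm{Id}$. We have $\|\psi_t^{-1}\phi_t\psi_t\|=D(t)$, and this
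conjugate path is generated by $(H_t+u\circ\phi_t^{-1}-u)\circ\psi_t$. Therefore
$$|D'(t_0)|\leq\osc_M\,(h+u\circ f^{-1}-u).$$
For $u=\sum_{j=0}^{k-1}\bigl(1-\frac{j+1}{k}\bigr)\,h\circ f^{-j}$, the function on the
right is the Birkhoff average $B_k=\frac1k\sum_{j=0}^{k-1}h\circ f^{-j}$.

Let $Q$ be a compact neighbourhood of the supports of $f$ and $h$. It is $f$-invariant,
and $B_k$ attains its maximum at some $x_k\in Q$. Every weak limit of the measures
$\frac1k\sum_{j=0}^{k-1}\delta_{f^{-j}(x_k)}$ belongs to $\Inv(f)$. Hence
$\limsup_k\max B_k\leq\sup_{\nu\in\Inv(f)}\int h\,d\nu$. The same argument for $-h$ ends
the proof.
\end{proof}

\section{Contracting and sweeping}

We now describe the two kinds of paths to which these lemmas will be applied.

Suppose that $M$ is contracting. Note that $M$ is not compact, so that $\sigma_\phi$ is
unique. By Cartan's formula, for $\phi=\phi_H^1$ it is given by
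\begin{equation}\label{sigma}
\sigma_\phi=\int_0^1\bigl(H_t+\lambda(X_{H_t})\bigr)\circ\phi_H^t\,dt .
\end{equation}
Let $s\in(0,1]$. If $u$ is a compactly supported function, we denote by $u_{[s]}$ the
function $u\circ\rho_s^{-1}$, extended by $0$ outside $\rho_s(M)$. Similarly, for a fixed
$\phi\in\Ham(M)$, we denote from now on by $\phi_s$ the map $\rho_s\phi\rho_s^{-1}$,
extended by the identity.

\begin{lemma}[Contracting]\label{lemma contracting}
We have $\phi_s\in\Ham(M)$ and $\|\phi_s\|\leq s\|\phi\|$. On any interval $[s_0,1]$ with
$s_0>0$, the path $(\phi_s)$ is generated by $(\sigma_\phi\circ\phi^{-1})_{[s]}$.
\end{lemma}

\begin{proof}
If $\phi$ is the time-one map of $H_t$, then $\phi_s$ is the time-one map of
$s\,(H_t)_{[s]}$. This gives the first assertion. Differentiating the relation
$\phi_s\rho_s=\rho_s\phi$, we see that the velocity field of the path is
$V_s=\frac1s\bigl(Z-(\phi_s)_*Z\bigr)$. Since
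$\phi_s^*\lambda-\lambda=s\,d(\sigma_\phi)_{[s]}$, we get
$$\omega(V_s,\cdot)=\tfrac1s\bigl(\lambda-(\phi_s)_*\lambda\bigr)
=d\bigl((\sigma_\phi)_{[s]}\circ\phi_s^{-1}\bigr)
=d(\sigma_\phi\circ\phi^{-1})_{[s]}.\qedhere$$
\end{proof}

The next lemma holds on any symplectic manifold. Its point is that the bound does not
depend on the length of the path.

\begin{lemma}[Sweeping]\label{lemma sweeping}
Let $G$ be a bounded smooth function, not necessarily compactly supported, whose
Hamiltonian flow $(g^r)$ is complete. Let $F$ be a continuous function which is
non-decreasing along this flow. Let $(\theta_s)_{s\in[s_0,1]}$ be a path generated by
$P$, such that all $\theta_s$ and $P_s$ are supported in a compact set $W$. Suppose that
there are $t,\delta>0$ with
$$F(g^t\theta_s(x))\geq F(x)+\delta\qquad\text{for all }x\in W,\ s\in[s_0,1].$$
Then $\|\theta_1\|\leq\|\theta_{s_0}\|+2t\osc_M G$.
\end{lemma}

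\begin{proof}
We may assume that $\inf G=0$. Fix a positive integer $k$ and consider the compact sets
$W_j=\bigcup_{0\leq r\leq jt}g^r(W)$. Let $\chi:M\to[0,1]$ be smooth, compactly supported
and equal to $1$ near $W_k$. The time-$t$ map $\psi$ of $\chi G$ coincides with $g^t$ on
$W_{k-1}$, and $\|\psi\|\leq t\osc G$. We set $f_s=\psi\theta_s$.

Each $W_j$ contains $W$, hence is preserved by $\theta_s$. By induction, for $x\in W$ and
$0\leq j\leq k$,
$$f_s^j(x)=(g^t\theta_s)^j(x)\in W_j.$$
Along this piece of orbit, $F$ never decreases, and it increases by at least $\delta$
after each visit to $W$. So there are at most $m=1+\delta^{-1}\osc_WF$ visits. Now take
any $k$ consecutive points of any orbit of $f_s$. Starting from the first one which lies
in $W$, we see that at most $m$ of them lie in $W$. By integration,
$$\nu(W)\leq m/k\qquad\text{for all }\nu\in\Inv(f_s).$$

The path $(f_s)$ is generated by $P_s\circ\psi^{-1}$. This function is supported in
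$\psi(W)=f_s(W)$, which has the same measure as $W$. Lemma \ref{lemma measures} gives
$\|f_1\|\leq\|f_{s_0}\|+\frac{2m}{k}(1-s_0)\max|P|$, and therefore
$$\|\theta_1\|\leq\|\theta_{s_0}\|+2t\osc G+\frac{2m}{k}(1-s_0)\max|P|.$$
Since $m$ and $P$ do not depend on $k$, we conclude by letting $k\to\infty$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{theo action}]
Let $\phi\in\Ham(M)$ be such that $\phi(K)=L$. Let $f$ be a compactly supported extension
of $f_K$ to $M$, with $f=0$ if $K$ is not compact. The function
$(f+\sigma_\phi)\circ\phi^{-1}$ restricts to a primitive of $\lambda|_L$, which we may
take as $f_L$. Thus $\A$ is the restriction to $K\cap L$ of
$$a=(f+\sigma_\phi)\circ\phi^{-1}-f.$$
Let $(\alpha_s)$ be the path generated by $f_{[s]}$, with $\alpha_1=\mathrm{Id}$. For
$s\in[\frac12,1]$ we set
$$L_s=\alpha_s^{-1}\phi_s\alpha_s(K).$$
Then $L_1=L$ and $d(K,L_{1/2})\leq\|\phi_{1/2}\|\leq\frac12\|\phi\|$. By Lemma
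\ref{lemma contracting} and \eqref{composition}, the path $(\alpha_s^{-1}\phi_s\alpha_s)$
is generated by $H_s=a_{[s]}\circ\alpha_s$. We claim that every value of $H_s$ on
$K\cap L_s$ is a value of $\A$.

Suppose first that $K$ is compact. On the Lagrangian $\rho_s(K)$, the forms
$\frac1s\lambda$ and $df_{[s]}$ coincide, so $X_{f_{[s]}}-\frac1sZ$ is tangent to
$\rho_s(K)$. This means that
\begin{equation}\label{isotopy}
\alpha_s(K)=\rho_s(K).
\end{equation}
Hence $\alpha_s(K\cap L_s)=\rho_s(K\cap L)$, and the claim follows.

Suppose now that $K$ is not compact. Then $\alpha_s=\mathrm{Id}$. The field $Z$ is tangent
to the closed set $K$, so $K\cap\rho_s(M)=\rho_s(K)$. Therefore $K\cap L_s$ is the union
of $\rho_s(K\cap L)$ and of $K\setminus\rho_s(M)$. On the first set, $H_s$ takes the
values of $\A$. On the second one it vanishes, and so does $\A$ outside a compact subset
of $K$. The claim is proved.

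Lemma \ref{lemma intersection} now gives
$$d(K,L)\leq d(K,L_{1/2})+\tfrac12\osc_{K\cap L}\A
\leq\tfrac12\|\phi\|+\tfrac12\osc_{K\cap L}\A.$$
Taking the infimum over $\phi$ replaces $\|\phi\|$ by $d(K,L)$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo mean action}]
The set $I=\{\int\sigma_\phi\,d\nu\,|\,\nu\in\Inv(\phi)\}$ is an interval. It contains
$0$, as a Dirac mass outside the supports of $\phi$ and $\sigma_\phi$ shows. Any element
of $\Inv(\phi_s)$ is a convex combination of a measure $(\rho_s)_*\nu$, with
$\nu\in\Inv(\phi)$, and of a measure carried by $M\setminus\rho_s(M)$. The integrals of
$(\sigma_\phi\circ\phi^{-1})_{[s]}$ against these two measures are
$\int\sigma_\phi\,d\nu$ and $0$, and both lie in $I$. Lemmas \ref{lemma measures} and
\ref{lemma contracting}, applied on $[\frac12,1]$, give
$\|\phi\|\leq\frac12\|\phi\|+\frac12\,\mathrm{length}(I)$.
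\end{proof}

\begin{proof}[Proof of Theorem \ref{theo stein}]
We endow $M\subset\C^N$ with the restriction of
$\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$. The Liouville field is the orthogonal projection
of $z/2$ to $TM$, that is, the gradient of $|z|^2/4$. In particular $M$ is contracting.
After enlarging $W$, we may assume that $W=M\cap\{|z|\leq R\}$. Then
$\rho_s(W)\subset W$ for $s\leq1$.

Let $\phi\neq\mathrm{Id}$ be supported in $W$. The function $\sigma_\phi$ has compact
support and is locally constant on $M\setminus W$. By the maximum principle, $|z|^2$ has
no local maximum on $M$, so all components of $M\setminus W$ are unbounded. Hence
$\sigma_\phi$ is supported in $W$. By Lemma \ref{lemma contracting}, so are the maps
$\phi_s$ and the Hamiltonian of the path they form.

We now construct functions $F$ and $G$ depending only on $W$. The pairs $(z,\ell)$, where
$z\in M$ and $\ell$ is a complex linear form vanishing on $T_zM$, make up a manifold of
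complex dimension $N$. By Sard's theorem applied to $(z,\ell)\mapsto\ell$, some linear
form restricts to a function $h:M\to\C$ whose critical set $\Sigma$ is discrete. The
Hamiltonian field of $\operatorname{Im}h$ is the gradient of $\operatorname{Re}h$ for the
induced metric. It is bounded, hence complete, and it vanishes only on $\Sigma$.

The set $\Sigma\cap W$ is finite, and $M\setminus(\Sigma\setminus W)$ is open and
connected. So a Hamiltonian diffeomorphism supported in this open set moves
$\Sigma\cap W$ out of $W$. Let $\tau$ be its inverse, so that
$\tau(W)\cap\Sigma=\emptyset$, and set
$$F=\operatorname{Re}(h\circ\tau),\qquad G=\arctan\operatorname{Im}(h\circ\tau).$$
The flow $(g^r)$ of $G$ is complete and $\osc G\leq\pi$. The function $dF(X_G)$ is
non-negative on $M$ and positive on $W$. Thus there are $c,t_0>0$ such that
$$F(g^t(x))\geq F(x)+ct\qquad\text{for }x\in W,\ 0\leq t\leq t_0.$$

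Let $\Lambda>0$ be a common Lipschitz constant on $W$ for the functions $F\circ\rho_s$,
$s\in[\frac12,1]$. Since $\phi_s\rho_s=\rho_s\phi$, and $\phi_s$ is the identity outside
$\rho_s(W)$, we have $|F\circ\phi_s-F|\leq\Lambda|\phi|$ for these values of $s$. Let
$t=2\Lambda|\phi|/c$, and suppose that $|\phi|\leq\eps_0=ct_0/(2\Lambda)$. Then
$$F(g^t\phi_s(x))\geq F(\phi_s(x))+ct\geq F(x)+\Lambda|\phi|\qquad\text{for }x\in W.$$
Lemma \ref{lemma sweeping} applies to the path $(\phi_s)_{s\in[1/2,1]}$ and gives
$\|\phi\|\leq\frac12\|\phi\|+2\pi t$. This is the required inequality, with
$C=8\pi\Lambda/c$.

In $\R^{2n}$, we take for $W$ the convex hull of the support of $\phi$. After a unitary
map and a translation, $W$ contains the origin and $y_1(W)$ has length at most $w$. The
complement of $W$ is connected and $\rho_s(z)=\sqrt s\,z$, so all supports lie in $W$ as
before. Let $F=x_1$ and $G=u(y_1)$, where $u$ is smooth and non-decreasing, $u'=1$ on
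$y_1(W)$ and $\osc u\leq w+\eps$. On $W$, the map $g^t$ adds $t$ to $x_1$, while
$|\phi_s|\leq|\phi|$. Lemma \ref{lemma sweeping} therefore applies for any $t>|\phi|$ and
any $s_0\in(0,1)$. It gives $(1-s_0)\|\phi\|\leq2t(w+\eps)$. We let $t\to|\phi|$ and
$s_0,\eps\to0$.
\end{proof}

For Theorem \ref{theo lagrangian C0}, we first treat Lagrangians which coincide with $K$
in a fixed open set.

\begin{lemma}\label{lemma open set}
Let $M$ and $K$ be as in Theorem \ref{theo lagrangian C0}, and let $U$ be an open set
which meets $K$. There exist $C,\eps_0>0$ with the following property. If $L$ is
Hamiltonian isotopic to $K$ in $M$, satisfies $L\cap U=K\cap U$, and lies in the
$\eps$-neighbourhood of $K$ with $0<\eps\leq\eps_0$, then $d(K,L)\leq C\eps$.
\end{lemma}

We prove the lemma after deducing the theorem from it. The use of a function with all its
critical points in $U$, and the reduction to maps which fix an open set, are modelled on
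the arguments given for spectral invariants in \cite{seyfaddini-paths,bhs}.

\begin{proof}[Proof of Theorem \ref{theo lagrangian C0}]
Let $\widehat M$ be the completion, and extend $\phi$ to it by the identity. Fix two
distinct points $x,y\in K$. Fix also $\tau\in\Ham(\widehat M)$ which sends $x$ outside the
closure $\overline M$ and is the identity on a ball $B(y,2r)$. We set
$$\phi'=\tau^{-1}\phi\,\tau,\qquad\phi''=\phi^{-1}\phi'.$$
Since $\tau^{-1}$ is Lipschitz, both $|\phi'|$ and $|\phi''|$ are at most $C_1|\phi|$,
with $C_1$ independent of $\phi$. The map $\phi'$ is the identity on the neighbourhood
$\tau^{-1}(\widehat M\setminus\overline M)$ of $x$. If $|\phi|<r$, then $\phi'=\phi$ on
$B(y,r)$, so $\phi''$ is the identity on this ball.

For $|\phi|$ small enough, the exact Lagrangians $\phi'(K)$ and $\phi''(K)$ lie in $M$.
Let $L$ be one of them. We check that it is Hamiltonian isotopic to $K$ inside $M$. For
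small $s$, conjugation by $\rho_s$ turns an isotopy from $K$ to $L$ in $\widehat M$ into
an isotopy from $\rho_s(K)$ to $\rho_s(L)$ supported in $M$. Moreover \eqref{isotopy},
which holds for all $s\in(0,1]$, shows that $\rho_s(K)$ and $\rho_s(L)$ are Hamiltonian
isotopic in $M$ to $K$ and $L$ respectively.

Hence Lemma \ref{lemma open set} applies to both Lagrangians, with open sets which do not
depend on $\phi$. It remains to write
$$d(K,\phi(K))\leq d(K,\phi'(K))+d(\phi'(K),\phi(K))
=d(K,\phi'(K))+d(\phi''(K),K).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma open set}]
Identify a neighbourhood of $K$ with $T=\{|p|<r\}\subset T^*K$. Taking $r$ small, we can
find an open ball $\Delta\subset K$ such that the part of $T$ above $\Delta$ lies in $U$.
Choose a Morse function $g$ on $K$ whose critical points all lie in $\Delta$, and rescale
it so that $|dg|\geq1$ outside $\Delta$.

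There is a constant $C_2$ such that, for small $\eps$, the $\eps$-neighbourhood of $K$ is
contained in $\{|p|<t\}$, where $t=C_2\eps$. For small $\eps$, the graph $K'$ of $t\,dg$
lies in $T$. It is the image of $K$ under the time-one map of the Hamiltonian
$\pm t(g-\min g)$, cut off near the boundary of $T$. In particular $d(K,K')\leq t\osc g$.

The Lagrangians $K'$ and $L$ do not meet above $K\setminus\Delta$, where $|p|\geq t$ on
$K'$. Above $\Delta$, the Lagrangian $L$ is the zero section. So $K'\cap L$ is the
critical set of $g$. The orbits of these points are constant, and \eqref{sigma} shows that
$f_{K'}-f_K$ equals $\pm tg$ there, up to an additive constant. Moreover $f_L-f_K$ is
constant on the connected set $\Delta$. The action gap of $(K',L)$ is thus $t\osc g$, and
Theorem \ref{theo action} gives $d(K',L)\leq t\osc g$. Finally
$d(K,L)\leq2C_2(\osc g)\,\eps$.
\end{proof}

We end by returning to the disk. The comparison below, between winding around a point and
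turning of the tangent, is of a known type (see \cite{florio}).

\begin{proof}[Proof of Corollary \ref{corol disk}]
Here $L_0$ is the real diameter, and $L\cap L_0$ consists of two end segments and of
transverse points $x_1,\ldots,x_N$, ordered along $L$. For $x,y\in L\cap L_0$, consider
the loop which follows $L$ from $x$ to $y$ and comes back along $L_0$. Let $w(z)$ be its
winding number around a point $z\notin L\cup L_0$. By Stokes' formula,
$\A(y)-\A(x)=\int w\,\omega$. The disk has area $1$, so by Theorem \ref{theo action} it
suffices to prove that $|w|\leq\frac m2+2$, where $m=\mu_{\max}-\mu_{\min}$.

This inequality is unaffected by orientation preserving homeomorphisms of the plane which
fix the real axis pointwise. So we may replace each arc of $L\setminus L_0$ by the
half-circle with the same ends and on the same side, and round off the two resulting
corners. We then extend $L$ along the real axis to a $C^1$ embedding $\gamma:\R\to\C$.
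Let $\vartheta$ be the continuous argument of $\gamma'$ which vanishes near $+\infty$. By
definition, $\mu$ changes by $+1$ along a counterclockwise half-circle and by $-1$ along a
clockwise one. So $\vartheta-\pi\mu$ has the same value at all the $x_i$. Taking the first
and last arcs into account, we get $\osc\vartheta\leq\pi(m+2)$.

Let $\Gamma=\log(\gamma-z)$, with the determination for which
$\beta=\operatorname{Im}\Gamma$ tends to $0$ at $+\infty$. This is an embedded curve with
tangent angle $\vartheta-\beta$. For $u\leq v$, let $\Theta(u,v)$ be the continuous
argument of $\Gamma(v)-\Gamma(u)$ such that $\Theta(u,u)=\vartheta(u)-\beta(u)$. When
$v\to+\infty$, it tends to a multiple of $2\pi$, locally uniformly in $u$. Taking $u$
large shows that this multiple is $0$.

Suppose that $\beta\leq\beta(u)$ on $[u,+\infty)$. Then $\sin\Theta(u,v)\leq0$ for all
$v\geq u$, so $\Theta(u,\cdot)$ stays in $[-\pi,0]$. In particular
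$\beta(u)\leq\vartheta(u)+\pi$. Since $\beta$ tends to $0$ at $+\infty$, any positive
value of $\beta$ is bounded by its value at such a point $u$. As $\max\vartheta\geq0$, we
get $\beta\leq\max\vartheta+\pi$ everywhere. Symmetrically
$\beta\geq\min\vartheta-\pi$. Hence $\osc\beta\leq\pi(m+4)$. A segment of $L_0$ is seen
from $z$ under an angle less than $\pi$, so $2|w(z)|<m+5$. Both sides are integers, which
gives $|w(z)|\leq\frac m2+2$.
\end{proof}

\end{document}
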